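\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\GT}{\mathcal G_{\mathrm{(T)}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

\title[Measure equivalence of property (T) groups]{The complexity of measure equivalence for property (T) groups}
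\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realize every $\sigma$-compact equivalence relation on $\{0,1\}^{\N}$ as measure equivalence within a continuous family $\{G_x\}_{x\in\{0,1\}^{\N}}$ of torsion-free ICC groups with property (T) and vanishing $\ell^2$-Betti numbers.

We also prove that no other equivalence relation can be realized in this way, because measure equivalence of property (T) groups is itself $\sigma$-compact. It is therefore a complete $K_\sigma$ equivalence relation, and the same holds for orbit equivalence. The upper bound rests on the fact that cocycles of property (T) groups are, up to cohomology, automatically $L^p$-integrable for some $p>0$.
\end{abstract}

\maketitle

\section{Introduction}

Following Gromov \cite{Gr}, countable groups $G$ and $H$ are called \emph{measure equivalent} when they act on one measure space by commuting measure preserving transformations, each with a fundamental domain of finite measure (see \cite{Fu}). If the two fundamental domains can be taken equal, the groups are \emph{orbit equivalent}. If only the fundamental domain of $H$ is required to have finite measure, then $G$ \emph{measurably embeds} into $H$ \cite{DKLMT}.

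The infinite amenable groups form a single measure equivalence class \cite{OW}. For groups with Kazhdan's property (T), even the number of classes was determined only recently. Gaboriau \cite{Ga} proved that measure equivalence preserves the sequence of $\ell^2$-Betti numbers up to a scalar. With this invariant, L\'opez Neumann \cite{LN} separated infinitely many finitely presented simple property (T) groups, Fournier-Facio and Sun \cite{FSu} separated continuum many torsion-free property (T) groups, and Fournier-Facio and Sauer \cite{FSa} separated continuum many simple ones.

Ioana and Tucker-Drob \cite[Theorem 1.1]{IT} used wreath-like products to obtain a continuum of pairwise non-measure equivalent, torsion-free, ICC property (T) groups all of whose $\ell^2$-Betti numbers vanish. They also showed that measure equivalence of such groups is at least as complicated as every countable Borel equivalence relation \cite[Theorem 1.2]{IT}. This leads to the question of exactly which equivalence relations occur as measure equivalence in a family of property (T) groups. We answer it here. Recall that a set is $K_\sigma$ if it is a countable union of compact sets.

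\begin{theorem}\label{A}
Let $\mathcal R$ be a $K_\sigma$ equivalence relation on $\{0,1\}^{\N}$. There is a continuous family $\{G_x\}_{x\in\{0,1\}^{\N}}$ of quotients of one property (T) group such that
\begin{enumerate}
\item if $(x,y)\in\mathcal R$, then $G_x$ and $G_y$ are orbit equivalent;
\item if $(x,y)\notin\mathcal R$, then neither of $G_x$ and $G_y$ measurably embeds into the other.
\end{enumerate}
Moreover, the groups $G_x$ are ICC and torsion-free, and all of their $\ell^2$-Betti numbers vanish.
\end{theorem}

When $\mathcal R$ is equality, this gives \cite[Theorem 1.1]{IT} with non-equivalence strengthened to non-embeddability. Our second result shows that the hypothesis on $\mathcal R$ is necessary. We write $\GT$ for the space of marked property (T) groups; the terminology is reviewed in \S\ref{sec:Borel}.

\begin{theorem}\label{B}
Let $\simeq$ be measure equivalence, orbit equivalence, or mutual measurable embeddability on $\GT$. Then
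\begin{enumerate}
\item $\simeq$ is a $K_\sigma$ subset of $\GT\times\GT$, and in particular is Borel;
\item every $K_\sigma$ equivalence relation is Borel reducible to $\simeq$, by a reduction whose values are ICC, torsion-free groups with vanishing $\ell^2$-Betti numbers.
\end{enumerate}
\end{theorem}

Thus all three relations are complete $K_\sigma$. Part (2) contains the lower bound of \cite[Theorem 1.2(1)]{IT} and is strictly stronger. Indeed, by the theorem of Kechris and Louveau \cite{KL} on the relation $E_1$, it implies that $\simeq$ is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group. In particular, classifying property (T) groups up to measure equivalence is strictly harder than classifying them up to isomorphism. As for part (1), the definition of measure equivalence only shows that this relation is analytic. Our proof of (1) uses property (T) in an essential way and says nothing about other finitely generated groups.

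We now describe the proofs, which have four ingredients. Put $I_n=\{j\in\N\mid n!\le j<(n+1)!\}$.
\begin{enumerate}
\item (Theorem \ref{integrable}) For every property (T) group there is $p>0$ such that all of its cocycles over ergodic actions, with finitely generated targets, are cohomologous to $L^p$-integrable cocycles.
\vskip 0.05in
\item (Proposition \ref{groups}) There is a continuous family $\{G(v)\}_{v\in\Z^{\N}}$ of torsion-free property (T) groups, all of which are extensions of one group by $\Z^3$. The sequence $v$ specifies the extension.
\vskip 0.05in
\item (Theorem \ref{OE}) If $v-w$ is bounded, then $G(v)$ and $G(w)$ are orbit equivalent.
\vskip 0.05in
\item (Theorem \ref{rigid}) If $v,w$ are constant on each $I_n$ and $G(w)$ measurably embeds into $G(v)$, then $v$ is bounded on the set where $w$ vanishes.
\end{enumerate}

Integrability of cocycles usually appears as a hypothesis, as in \cite{BFS,DKLMT}. We derive (1) from Ozawa's sum of squares characterization of property (T) \cite{Oz}. The majority vote used in the proof is related to the known local rigidity of cocycles of property (T) groups \cite[Proposition 5.14]{Fu}.

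The groups in (2) have the form $(\Z^3\otimes M_v)\rtimes(\Gamma\times B)$, where $\Gamma<\SL_3(\Z)$, the group $B$ is hyperbolic, and $M_v$ is a $\Z[B]$-module defined by two kinds of relations. Those of the first kind are modelled on the expander codes of Tanner \cite{Ta} and Sipser and Spielman \cite{SS}, and they are responsible for property (T). Those of the second kind say that three translates of a generator $\y$ add up to $v_j\z$, where $\z$ is fixed by $B$. To prove (3) we solve these relations in random variables, with $\z=1$. Taking expectations shows that integrable random variables cannot do this for non-constant $v$. However, Chen and Shepp \cite{CS} discovered that three non-integrable random variables with prescribed laws can be coupled so as to have different constant sums, and we use an explicit example due to Puccetti, Rigo, Wang and Wang \cite{PRWW}. To prove (4) we show that a measurable embedding must respect the relations of the second kind. This step uses work of Adams \cite{Ad} and the treatment of cocycles into hyperbolic groups in \cite[\S3]{IT}.

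After a change of parameters, (3) and (4) give a family indexed by $\Z^{\N}$ in which two groups are measure equivalent exactly when their indices differ by a bounded sequence. That relation is complete $K_\sigma$ by a theorem of Rosendal \cite{Ro}, which leads to Theorems \ref{A} and \ref{B}(2). Finally, (1) allows us to take limits of couplings, and this gives Theorem \ref{B}(1).

\section{Preliminaries}

\subsection{Terminology}
We put $\N=\{1,2,\dots\}$. Groups are countable unless stated otherwise. In a finitely generated group, $|g|$ denotes word length with respect to a fixed finite generating set, and the distance between $g$ and $h$ is $|g^{-1}h|$. The set $\Quot(V)$ of quotients of a group $V$ is a compact space, by identifying $V/N$ with $N\in\{0,1\}^V$.

Let $G\curvearrowright(X,\mu)$ be a probability measure preserving (\emph{pmp}) action on a standard probability space. A \emph{cocycle} is a measurable map $c:G\times X\to H$ with $c(gg',x)=c(g,g'x)c(g',x)$ almost everywhere. The cocycles \emph{cohomologous} to $c$ are those of the form
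\[
c^\varphi(g,x)=\varphi(gx)c(g,x)\varphi(x)^{-1},
\]
with $\varphi:X\to H$ measurable. A measurable map $f$ from $X$ to an $H$-set is \emph{$c$-equivariant} if $f(gx)=c(g,x)f(x)$ almost everywhere, for all $g\in G$. For $L<G$ we write $c|L$ for the restriction of $c$ to $L\times X$.

\subsection{Measure equivalence}\label{sec:ME}
A \emph{coupling} of $G$ and $H$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with a measure preserving action of $G\times H$, such that $G$ has a fundamental domain $Y$ and $H$ has a fundamental domain $X$ with $m(X)<\infty$. Thus $G$ measurably embeds into $H$ if a coupling exists. The groups are measure equivalent if one can also arrange that $m(Y)<\infty$, and orbit equivalent if one can arrange that $X=Y$. The last condition holds exactly when $G$ and $H$ have essentially free pmp actions with the same orbits (see \cite{Fu}).

A coupling determines a pmp action of $G$ on $X$, with the normalized measure, and a cocycle $\alpha:G\times X\to H$, by the rule $g\cdot x=g\alpha(g,x)x\in X$. Passing to the fundamental domain $\{\varphi(x)x\mid x\in X\}$ changes $\alpha$ to $\alpha^\varphi$. If $m(Y)<\infty$, there is likewise a cocycle $\beta:H\times Y\to G$ over a pmp action. By ergodic decomposition, each of the three relations can be witnessed by an ergodic coupling, and then $G\curvearrowright X$ is ergodic.

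\subsection{Trivial, tight and injective cocycles}

\begin{definition}
Let $c:G\times X\to H$ be a cocycle over a pmp action.
\begin{enumerate}
\item $c$ is \emph{trivial} if it is cohomologous to the constant cocycle $e$, and \emph{nowhere trivial} if none of its restrictions to non-null invariant sets is trivial.
\item $c$ is \emph{tight} if for every $\varepsilon>0$ there is a finite set $F\subset H$ such that $\mu\{c(g,\cdot)\notin F\}<\varepsilon$ for all $g\in G$.
\item $c$ is \emph{injective} if there is a measurable partition $X=\bigsqcup_{n\in\N}X_n$ such that $c(g,x)\ne e$ for all $g\ne e$, all $n$, and a.e. $x\in X_n\cap g^{-1}X_n$.
\end{enumerate}
\end{definition}

These properties pass from $c$ to $c^\varphi$; for (3), refine the partition by the values of $\varphi$. Note also that $c$ is trivial as soon as there is a $c$-equivariant map into a countable set on which $H$ acts freely.

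\begin{lemma}\label{injective}
The cocycle $\alpha$ of a coupling is injective. If $c$ is any injective cocycle and $\varepsilon>0$, then there is $K$ such that
\[
\sum_{g\in D}\mu\{c(g,\cdot)\in F\}\le\varepsilon|D|+K|F|\quad\text{for all finite }D\subset G,\ F\subset H.
\]
In particular, $c(g,\cdot)\to\infty$ in measure as $g\to\infty$.
\end{lemma}

\begin{proof}
For the first assertion use the partition of $X$ into the sets $X\cap gY$, $g\in G$. For the second, choose $K$ with $\mu(\bigcup_{n>K}X_n)<\varepsilon$. For a.e. $x$ and each $n\le K$, the map $g\mapsto c(g,x)$ is injective on $\{g\mid gx\in X_n\}$. So at most $K|F|$ elements $g$ satisfy both $c(g,x)\in F$ and $gx\in\bigcup_{n\le K}X_n$. Now integrate over $x$.
\end{proof}

We collect the known facts about cocycles that will be needed.

\begin{proposition}\label{facts}
Let $G\curvearrowright(X,\mu)$ be a pmp action and $c:G\times X\to H$ a cocycle into a torsion-free group.
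\begin{enumerate}
\item If $c$ is nowhere trivial, then $c(g_n,\cdot)\to\infty$ in measure for some sequence $g_n\in G$. The cocycle $c$ is trivial if and only if it is tight, and this holds whenever it is tight on a.e. ergodic component.
\item Suppose that $G$ has property (T). Over an ergodic pmp action of $G$, every cocycle into a locally compact second countable group with the Haagerup property is cohomologous to a cocycle into a compact subgroup. In particular, if $H$ is abelian, then $c$ is trivial.
\item If $G$ is a lattice in $\SL_3(\R)$ and $H$ is hyperbolic, then $c$ is trivial.
\item If $G$ has property (T), the action is ergodic, $H$ is hyperbolic, and $A\lhd G$ is amenable, then $c|A$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If there is no such sequence, then $\inf_g\mu\{c(g,\cdot)\in F\}>0$ for some finite $F$. Let $G$ act on $X\times H$ by $g(x,h)=(gx,c(g,x)h)$. The vector of least norm in the closed convex hull of the orbit of $1_{X\times\{e\}}\in L^2(X\times H)$ is then nonzero and invariant. Taking the set where it is maximal in each fiber, we get an equivariant map from a non-null invariant set to the nonempty finite subsets of $H$. As $H$ is torsion-free, it acts freely on these subsets. This proves the first assertion. By exhaustion, tight cocycles are trivial, and the converse is clear. The last assertion follows from dominated convergence.

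(2) This is \cite[Theorem 9.1.1]{Zi} for amenable targets and \cite{Jo} in general. For the last sentence combine this with (1).

(3) By (1) we may assume ergodicity. The statement is then Adams's theorem \cite{Ad}, applied to the induced action of $\SL_3(\R)$; see also \cite{MS}.

(4) We use the notions of amenable and elementary cocycles from \cite[Definition 2.1]{IT}. For torsion-free targets, the essentially trivial cocycles of that definition are our trivial cocycles. Averaging $\delta_{c(a,x)^{-1}}$ over F{\o}lner sets of $A$ shows that $c|A$ is amenable. Suppose it is not trivial. By normality and ergodicity it is nowhere trivial \cite[Lemma 3.3]{IT}. An amenable, nowhere trivial cocycle into a hyperbolic group is elementary \cite[Corollary 3.5]{IT}, and then so is its extension $c$ to the normalizer \cite[Proposition 3.6]{IT}. Elementary cocycles are amenable \cite[Corollary 3.5]{IT}, and amenable cocycles of property (T) groups are trivial \cite[Proposition 2.2(3)]{IT}. This is a contradiction.
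\end{proof}

\section{Cocycle integrability}

This section is devoted to the following theorem, which enters into both the upper and the lower bound.

\begin{theorem}\label{integrable}
For every property (T) group $G$ there is $p\in(0,1)$ with the following property. If $G\curvearrowright(X,\mu)$ is an ergodic pmp action and $H$ is a finitely generated group, then every cocycle $c:G\times X\to H$ is cohomologous to a cocycle $c'$ such that
\[
\int_X|c'(g,x)|^p\,d\mu(x)<\infty\quad\text{for every }g\in G.
\]
\end{theorem}

Since $t\mapsto t^p$ is subadditive, the integral above is at most a constant times $|g|$. Markov's inequality therefore gives the following bound for $c'$, and hence, with a larger constant, for $c$.

\begin{corollary}\label{tail}
In the setting of Theorem \ref{integrable}, for every $\varepsilon>0$ there is $C$ such that $\mu\{|c(g,\cdot)|>C|g|^{1/p}\}<\varepsilon$ for all $g\in G$.
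\end{corollary}

Fix a finite symmetric generating set $S\ni e$ of $G$. In $\R[G]$, put
\[
\Delta=1-\frac1{|S|}\sum_{s\in S}s\qquad\text{and}\qquad\theta=1-\frac{\Delta}{2}.
\]
Call an element of $\R[G]$ a \emph{sum of squares} if it is a finite sum of elements $\xi\xi^*$. Both $\Delta$ and $2-\Delta$ are sums of squares, being equal to $\frac1{2|S|}\sum_s(1\mp s)(1\mp s)^*$. By Ozawa's theorem \cite{Oz}, there is $\kappa\in(0,1]$ such that $\Delta^2-\kappa\Delta$ is a sum of squares. In particular, in every unitary representation the spectrum of $\Delta$ lies in $\{0\}\cup[\kappa,2]$.

\begin{lemma}\label{sos}
For every $\eta>0$ there are a finitely supported probability measure $\sigma$ on $G$ with $\sigma(e)>0$ and finitely many $\xi_i\in\R[G]$ such that, with $\zeta_s=\sigma s-\sigma$,
\[
\sum_{s\in S}\zeta_s\zeta_s^*+\sum_i\xi_i\xi_i^*=\eta\Delta.
\]
\end{lemma}

\begin{proof}
The element
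\[
(1-\kappa/2)\Delta-\theta\Delta\theta=\tfrac12(\Delta^2-\kappa\Delta)+\tfrac14\Delta(2-\Delta)\Delta
\]
is a sum of squares. By induction, so is $(1-\kappa/2)^n\Delta-\theta^n\Delta\theta^n$. For $\sigma=\theta^n$ we have $\sum_s\zeta_s\zeta_s^*=2|S|\sigma\Delta\sigma$, so it suffices to choose $n$ with $2|S|(1-\kappa/2)^n\le\eta$.
\end{proof}

For a cocycle $c$ and $t>0$, write $\delta_c(t)=\mu\{x\mid\max_{s\in S}|c(s,x)|>t\}$. The main step halves this quantity at the cost of multiplying $t$ by a constant.

\begin{lemma}\label{halve}
There are $K,R\ge2$, depending only on $G$ and $S$, with the following property. If $c$ is as in Theorem \ref{integrable} and $\delta:=\delta_c(t)\le1/(10K)$, then there is $\varphi:X\to H$ with
\[
\mu\{\varphi\ne e\}\le K\delta\qquad\text{and}\qquad\delta_{c^\varphi}(Rt)\le\delta/2.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{sos} with $\eta=\kappa/(500|S|)$. Choose $r\in\N$ such that $\Sigma=S^r$ contains $(\supp\sigma)S$ and the supports of all $\xi_i$. Put $K=|\Sigma|+1$ and $C=\sum_s\|\zeta_s\|_1^2+\sum_i\|\xi_i\|_1^2$. Choose $N\in\N$ with $(C+1)K^3/N\le\eta$, and let $R=2^Nr$.

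For $x\in X$, consider the pseudometric on $G$ given by
\[
d_x(g,h)=|c(g,x)c(h,x)^{-1}|=|c(gh^{-1},hx)|.
\]
It satisfies $d_{sx}(g,h)=d_x(gs,hs)$. Let $X_1$ be the set of $x$ such that $|c(s,gx)|>t$ for some $s\in S$ and $g\in\Sigma$. Then $\mu(X_1)\le K\delta$, and for $x\notin X_1$ the $d_x$-diameter of $\Sigma$ is at most $2rt$.

Consider the $N$ disjoint intervals $(T,2T]$ with $T=2^nrt$, $1\le n\le N$. The set $d_x(\Sigma\times\Sigma)$ meets at most $K^2$ of them, and meets none if $x\notin X_1$. We can therefore fix one such $T\le Rt$ for which
\[
X_2=\{x\mid d_x(\Sigma\times\Sigma)\cap(T,2T]\ne\emptyset\}
\]
has measure at most $K^3\delta/N\le\eta\delta/(C+1)$. For $x\notin X_2$, the condition $d_x(g,h)\le T$ defines an equivalence relation on $\Sigma$. We call its classes \emph{$x$-classes}.

For $\zeta\in\R[G]$ supported in $\Sigma$, let $q_x(\zeta)=\sum\{\zeta(g)\zeta(h)\mid d_x(g,h)\le T\}$. We always have $|q_x(\zeta)|\le\|\zeta\|_1^2$, and if $x\notin X_2$, then $q_x(\zeta)=\sum_D\zeta(D)^2\ge0$, where $D$ runs over the $x$-classes. Moreover $\int q_x(\zeta)\,d\mu(x)=\phi(\zeta\zeta^*)$, where $\phi$ is the linear functional on $\R[G]$ with $\phi(g)=\mu\{|c(g,\cdot)|\le T\}$. Since $\phi(\Delta)\le\delta$, applying $\phi$ to the identity in Lemma \ref{sos} gives
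\begin{equation}\label{energy}
\int_{X\setminus X_2}\sum_{s\in S}q_x(\zeta_s)\,d\mu(x)\le\eta\delta+C\mu(X_2)\le2\eta\delta.
\end{equation}

Define
\[
f(x)=\max_{g\in\supp\sigma}\sigma\{h\mid d_x(g,h)\le T\},
\]
and choose measurably an element $g(x)$ attaining the maximum. For $x\notin X_1$ we have $f(x)=1$ and we take $g(x)=e$. For $x\notin X_2$ and $s\in S$, we have $f(x)=\max_D\sigma(D)$ and $f(sx)=\max_D(\sigma s)(D)$. These maxima are attained at the $x$-classes of $g(x)$ and of $g(sx)s$, respectively. In particular $|f(sx)-f(x)|^2\le q_x(\zeta_s)$. By ergodicity, the spectral gap and \eqref{energy},
\[
2|S|\kappa\operatorname{Var}(f)\le\sum_{s\in S}\int_X|f(sx)-f(x)|^2\,d\mu(x)\le(2+|S|)\eta\delta.
\]
So $\operatorname{Var}(f)\le2\eta\delta/\kappa$. Since $\int f\,d\mu\ge1-K\delta\ge0.9$, the set $X_3=\{f<0.8\}$ has measure at most $200\eta\delta/\kappa$. By \eqref{energy}, the set $X_4$ of $x\notin X_2$ with $\sum_sq_x(\zeta_s)\ge1/4$ has measure at most $8\eta\delta$.

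Put $\varphi(x)=c(g(x),x)$, so that $\varphi=e$ outside $X_1$. Let $x\notin X_2\cup SX_3\cup X_4$ and $s\in S$. The $x$-classes $D\ni g(x)$ and $D'\ni g(sx)s$ satisfy $\sigma(D)\ge0.8$ and $(\sigma s)(D')\ge0.8$. If they were different we would get $q_x(\zeta_s)\ge\zeta_s(D)^2\ge0.36$, contrary to $x\notin X_4$. Hence
\[
|c^\varphi(s,x)|=d_x(g(sx)s,g(x))\le T\le Rt.
\]
The excluded set has measure at most $(9+200|S|/\kappa)\eta\delta\le\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integrable}]
Choose $t$ with $\delta_c(t)\le1/(10K)$. Iterating Lemma \ref{halve}, we get cocycles $c_0=c$ and $c_{n+1}=c_n^{\varphi_n}$ with $\delta_{c_n}(R^nt)\le2^{-n}/(10K)$ and $\mu\{\varphi_n\ne e\}\le2^{-n}$. By the Borel--Cantelli lemma, the products $\varphi_n(x)\cdots\varphi_0(x)$ are a.e. eventually equal to some $\varphi(x)$. The cocycle $c'=c^\varphi$ agrees with $c_n$ on $S\times\{x\}$ unless $\varphi_l(sx)\ne e$ for some $l\ge n$ and $s\in S$. Therefore $\delta_{c'}(R^nt)\le(1+2|S|)2^{-n}$. If $p>0$ satisfies $R^p<2$, it follows that $|c'(g,\cdot)|^p$ is integrable for $g\in S$, and hence for all $g\in G$.
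\end{proof}

\section{A family of property (T) groups}\label{sec:groups}

In this section we construct the groups $G(v)$. We fix a torsion-free finite index subgroup $\Gamma<\SL_3(\Z)$ and an infinite torsion-free hyperbolic group $B$ with property (T), such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. The groups $\Gamma$ and $\Z^3\rtimes\Gamma$ have property (T) as well; see \cite{BHV}. We write $B_r$ for the ball of radius $r$ about $e$ in $B$.

\subsection{Two combinatorial lemmas}

\begin{lemma}\label{matrix}
Let $k$ be sufficiently large, $\ell=100k$ and $d=400k$. There is an $\ell\times d$ matrix $(\lambda_{ni})$ with $\lambda_{nn}=4d^2$ and all other entries in $\{0,1\}$ such that, over every field,
\begin{enumerate}
\item any $k$ columns are linearly independent;
\item every nontrivial linear combination of the rows has more than $k$ nonzero entries.
\end{enumerate}
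\end{lemma}

\begin{proof}
Over any field, a subspace of dimension $i$ contains at most $2^i$ vectors with entries in $\{0,1\}$. So a uniformly random $r\times n$ matrix with entries in $\{0,1\}$ has rank less than $r$ over a given field with probability at most $2^{r-n}$. We claim that a random $r\times2n$ matrix has rank $r$ over all fields simultaneously, except with probability at most $(1+r^2)2^{r-n}$. Indeed, if its left half has rank $r$ over $\Q$, fix a nonzero $r\times r$ minor of that half. This integer has absolute value at most $r!$, hence has at most $r^2$ prime divisors. For each of these primes we apply the first estimate to the right half.

Now choose the entries $\lambda_{ni}$, $n\ne i$, at random. Given $J\subset\{1,\dots,d\}$ with $|J|=k$, apply the claim to two submatrices, neither of which contains a diagonal entry. The first, transposed, consists of the columns in $J$ and $98k$ rows with indices outside $J$. The second consists of all $\ell$ rows and $296k$ columns with indices outside $J\cup\{1,\dots,\ell\}$. Each fails to have full rank over some field with probability at most $(1+\ell^2)2^{-48k}$. There are fewer than $2^{11k}$ sets $J$. So for large $k$ some choice of entries works for all $J$, and this gives (1) and (2).
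\end{proof}

Given elements $a_{j,i}\in B$, for $j\in\N$ and $i\in\{1,2,3\}$, we call a pair $\tau=(b,j)\in B\times\N$ a \emph{triangle of type $j$}. It has three \emph{corners} $(\tau,i)$, whose \emph{positions} are the elements $ba_{j,i}$. We put $R_j=\{a_{j,i}^{-1}a_{j,l}\mid i\ne l\}$.

\begin{lemma}\label{triples}
The elements $a_{j,i}$ can be chosen so that the following hold.
\begin{enumerate}
\item They freely generate a free subgroup of $B$.
\item If $j<j'$, $s\in R_j$ and $s'\in R_{j'}$, then $|s'|>(j|s|)^j$.
\item Let $r\ge0$ and let $\mathcal T$ be a nonempty finite set of triangles of types at least $r$. Partition their corners into classes so that the positions in each class form a set of diameter at most $r$. Then at least $|\mathcal T|+2$ classes are singletons.
\end{enumerate}
\end{lemma}

\begin{proof}
All but countably many points of the perfect compact space $\partial B$ have trivial stabilizer. Fix such a point $\omega$. To each symbol $c=a_{j,i}^{\pm1}$, for which we write $j(c)=j$, we assign a nonempty open set $U_c\subset\partial B$ such that
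\begin{itemize}
\item $\overline{U_c}$ is disjoint from $B_{j(c)}\omega$;
\item $gU_c\cap U_{c'}=\emptyset$ whenever $|g|\le\min(j(c),j(c'))$, unless $g=e$ and $c=c'$.
\end{itemize}
This is done in order of increasing $j(c)$. The union of the sets $B_{j(c')}\overline{U_{c'}}$ over the earlier symbols $c'$ is closed and omits $\omega$. So its complement contains a point outside $B\omega$ with trivial stabilizer, and we let $U_c$ be a small neighborhood of that point.

The pairs of attracting and repelling points of nontrivial elements of $B$ are dense in $\partial B\times\partial B$. Taking large powers, we can thus choose the $a_{j,i}$ so that $c(\partial B\setminus U_{c^{-1}})\subset U_c$ for all $c$. Their lengths can be made to grow as fast as we like, which gives (2). We claim that
\begin{equation}\label{pingpong}
c_1g_1c_2g_2\cdots c_ng_n\ne e
\end{equation}
whenever $n\ge1$, $j(c_t)\ge r$ and $|g_t|\le r$ for all $t$, and $g_t\ne e$ for all $t<n$ with $c_{t+1}=c_t^{-1}$. Indeed, descending induction on $t$ shows that $c_tg_t\cdots c_ng_n\omega\in U_{c_t}$, while $\omega\notin U_{c_1}$. The case $r=0$ gives (1).

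For (3), form the bipartite multigraph in which each corner is an edge joining its triangle to its class. Suppose it has a simple cycle, passing through distinct triangles $(b_t,j_t)$, $t\in\Z/n\Z$. Say the cycle enters the $t$-th triangle by corner $i_t$ and leaves it by corner $l_t\ne i_t$. The elements $g_t=(b_ta_{j_t,l_t})^{-1}b_{t+1}a_{j_{t+1},i_{t+1}}$ lie in $B_r$, and
\[
\prod_{t=1}^na_{j_t,i_t}^{-1}a_{j_t,l_t}g_t=e.
\]
If $t<n$ and $(j_t,l_t)=(j_{t+1},i_{t+1})$, then $g_t\ne e$ because the triangles are distinct. This contradicts \eqref{pingpong}. So the graph is a forest in which each of the $|\mathcal T|$ triangles has degree $3$, and it has at least $|\mathcal T|+2$ leaves.
\end{proof}

\subsection{The modules}
Fix elements $a_{j,i}$ as in Lemma \ref{triples}. We also fix $k\geq 3$, $\ell$, $d$ and $(\lambda_{ni})$ as in Lemma \ref{matrix}, together with $t_1,\dots,t_d\in B$ such that
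\begin{equation}\label{gap}
\Big\|\sum_{i=1}^d\pi(t_i)\Big\|\le\frac d{4000}=\frac k{10}
\end{equation}
for every unitary representation $\pi$ of $B$ without nonzero invariant vectors. This is possible by property (T): list all words of a sufficiently large length in a symmetric generating set containing $e$, and repeat the list a large multiple of $400$ times. Let $(\lambda'_{ni})$ be obtained from $(\lambda_{ni})$ by exchanging columns $i$ and $\ell+i$ for all $i\le\ell$.

Let $P$ be the free $\Z[B]$-module on generators $\y_1,\dots,\y_d$, and put $\y=\y_d$. We view the basis element $b\y_i$ as an \emph{edge} joining the \emph{vertices} $(b,0)$ and $(bt_i,1)$ of a bipartite multigraph on $B\times\{0,1\}$. The edges $b\y$ are called \emph{special}; each vertex lies on exactly one of them. To the vertices $(b,0)$ and $(b,1)$ we attach, respectively, the \emph{vertex relators}
\[
b\sum_{i=1}^d\lambda_{ni}\y_i\qquad\text{and}\qquad b\sum_{i=1}^d\lambda'_{ni}t_i^{-1}\y_i,\qquad1\le n\le\ell.
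\]
These involve only edges at the given vertex. To the triangle $(b,j)$ we attach the \emph{triangle relator} $br_j$, where
\[
r_j=(a_{j,1}+a_{j,2}+a_{j,3})\y.
\]

Let $\Z\z$ be a copy of $\Z$ on which $B$ acts trivially, and let $M$ be the quotient of $P\oplus\Z\z$ by the vertex relators. For $v\in\Z^{\N}$ define
\[
M_v=M/\langle br_j-v_j\z\mid b\in B,\ j\in\N\rangle.
\]
The module $\overline M=M_v/\Z\z$ is the quotient of $P$ by all relators, so it does not depend on $v$. We put $E=\Q\otimes\overline M$.

\begin{lemma}\label{isoperimetric}
Consider a nontrivial finite linear combination of relators with coefficients in a field. Let $\mathcal V$ and $\mathcal T$ be the sets of vertices and triangles having a relator with nonzero coefficient. Then the support of the combination contains at least $\max(2,|\mathcal V|+|\mathcal T|)$ edges.

Consequently, $\overline M$ and $M_v$ are torsion-free, $\z\ne0$ in $M_v$, and $\y\ne0$ in $E$.
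\end{lemma}

\begin{proof}
By Lemma \ref{matrix}(2), the contribution of each vertex of $\mathcal V$ is nonzero on at least $k$ non-special edges. By \eqref{gap} for the right regular representation, at most $k|\mathcal V|/20$ edges have both endpoints in $\mathcal V$. So the support contains at least $0.9k|\mathcal V|\ge2|\mathcal V|$ non-special edges. If $\mathcal T\ne\emptyset$, then Lemma \ref{triples}(3) with $r=0$ provides $|\mathcal T|+2$ special edges that occur in the relator of exactly one triangle of $\mathcal T$. At most $|\mathcal V|$ of them have an endpoint in $\mathcal V$, and the others belong to the support. This proves the estimate, which shows in particular that $\y\ne0$ in $E$.

It also shows that the relators are linearly independent over every field. Independence over $\Q$ implies that $\z$ has infinite order in $M_v$. Independence modulo a prime $q$ implies that $\overline M$ has no $q$-torsion. Hence $M_v$ is torsion-free as well.
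\end{proof}

The next lemma says that the triangle relators account for all relations among three distant elements.

\begin{lemma}\label{far}
For every finite dimensional subspace $U\subset E$ there is $C$ with the following property. Suppose that $g_1\eta_1+g_2\eta_2+g_3\eta_3=0$, where $\eta_1,\eta_2,\eta_3\in U$ are not all zero and $g_1,g_2,g_3\in B$ are at mutual distances greater than $C$. Then there are a triangle $(b,j)$, a permutation $\pi$ of $\{1,2,3\}$ and a nonzero $q\in\Q$ such that
\[
g_i\eta_i=q\,ba_{j,\pi(i)}\y\quad\text{and}\quad|g_i^{-1}ba_{j,\pi(i)}|\le C\qquad(i=1,2,3).
\]
\end{lemma}

\begin{proof}
Suppose there is a counterexample for each $C=n\in\N$; we omit $n$ from the notation. Fix a finite set $W$ of edges whose span in $E$ contains $U$, and lift $\eta_i$ to $\widetilde\eta_i\in\Q W\subset\Q\otimes P$. By Lemma \ref{isoperimetric}, $\sum_ig_i\widetilde\eta_i$ is a linear combination of the relators of at most $3|W|$ vertices and triangles. Mark the following points of $B$: the $g_i$, the first coordinates of these vertices, and the positions of the corners of these triangles.

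Passing to a subsequence, we may label the vertices and triangles by a fixed index set, and assume that the distance between any two marked points either stays bounded or tends to infinity. We may also assume that the type of each triangle is either constant or tends to infinity. In the second case we call the triangle \emph{long}. The marked points then fall into clusters of bounded diameter which move away from each other, and $g_1,g_2,g_3$ lie in distinct clusters.

Every term of our identity is a multiple of an edge $b\y_i$ with $b$ at bounded distance from the corresponding marked point. So for large $n$ the identity holds in each cluster separately. The relators of a vertex, or of a triangle of constant type, belong to a single cluster and vanish in $E$. Hence for each cluster $\mathcal K$ we have, in $E$,
\begin{equation}\label{cluster}
\sum_{g_i\in\mathcal K}g_i\eta_i=\sum q_\tau\,ba_{j,l}\y.
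\end{equation}
Here the right side runs over the corners $(\tau,l)$ in $\mathcal K$ of long triangles $\tau=(b,j)$, and $q_\tau\ne0$ is the coefficient of $br_j$.

Let $T$ be the number of long triangles. Since some $\eta_i$ is nonzero, $T\ge1$. By Lemma \ref{triples}(3), for large $n$ there are at least $T+2$ clusters for which the right side of \eqref{cluster} has exactly one term. As $\y\ne0$ in $E$, each of them contains some $g_i$. Thus $T=1$, and \eqref{cluster} shows that the conclusion of the lemma holds for large $n$. This is a contradiction.
\end{proof}

\begin{corollary}\label{far2}
\begin{enumerate}
\item $B$ acts freely on the set of nonzero finite dimensional subspaces of $E$.
\item For every $v\in\Z^{\N}$ and every finite set $F\subset\Q\otimes M_v$ there is $C$ with the following property. Suppose that $g_1\eta_1+g_2\eta_2+g_3\eta_3=0$, where $\eta_i\in F$, $\eta_1\notin\Q\z$, and the $g_i\in B$ are at mutual distances greater than $C$. Then there is $j$ such that $|v_j|\le C$ and $g_1^{-1}g_2\in B_CR_jB_C$.
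\end{enumerate}
\end{corollary}

\begin{proof}
(1) Suppose $gU=U$ with $g\ne e$, and let $0\ne\eta\in U$. For large $n$, the relation $\eta+g^n(-g^{-n}\eta)+g^{2n}0=0$ contradicts Lemma \ref{far}.

(2) Apply Lemma \ref{far} to the span of the image of $F$ in $E$. The elements $h_i=g_i^{-1}ba_{j,\pi(i)}$ lie in a fixed ball, and $g_1^{-1}g_2\in h_1R_jh_2^{-1}$. In $\Q\otimes M_v$ we have $\eta_i=qh_i\y+q_i\z$ for some $q_i\in\Q$. Since $h_i\y$ and $\z$ are linearly independent, $q$ and $q_i$ are determined by $\eta_i$ and $h_i$, so they take only finitely many values. Finally, $0=\sum_ig_i\eta_i=(qv_j+q_1+q_2+q_3)\z$ and $q\ne0$, which bounds $v_j$.
\end{proof}

\subsection{The groups}
Let $\Gamma$ act on $\Z^3$ in the standard way, and define
\[
V=(\Z^3\otimes M)\rtimes(\Gamma\times B),\qquad G(v)=(\Z^3\otimes M_v)\rtimes(\Gamma\times B).
\]
The quotient $\overline G$ of $G(v)$ by the normal subgroup $\Z^3\otimes\z\cong\Z^3$ does not depend on $v$.

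\begin{proposition}\label{groups}
The group $V$ has property (T), and $v\mapsto G(v)$ is a continuous map from $\Z^{\N}$ to $\Quot(V)$. Each $G(v)$ is ICC and torsion-free, and all of its $\ell^2$-Betti numbers vanish.
\end{proposition}

\begin{proof}
As is usual for semidirect products (see \cite{BHV,CT}), we establish property (T) by studying measures on the dual of $A=\Z^3\otimes M$. For $\eta\in M$, let $D(\eta)\subset\widehat A$ be the set of characters that are nontrivial on $\Z^3\otimes\eta$. Put
\[
Z_0=\bigcup_{i=1}^dD(\y_i),\qquad Z_1=\bigcup_{i=1}^dD(t_i^{-1}\y_i).
\]
By Lemma \ref{matrix}(1), any $k$ columns of $(\lambda_{ni})$ form a matrix with a left inverse over $\Z$. So in $M$, any $k$ edges at a vertex are integer combinations of the other edges at that vertex. It follows that each point of $Z_0$ lies in more than $k$ of the sets $D(\y_i)$, and each point of $Z_1$ lies in more than $k$ of the sets $D(t_i^{-1}\y_i)=t_i^{-1}D(\y_i)$.

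Let $\nu$ be an ergodic $B$-invariant probability measure on $\widehat A$, and let $\delta=\max(\nu(Z_0),\nu(Z_1))$. Applying \eqref{gap} to the functions of mean zero in $L^2(\nu)$, we get
\[
k\delta\le\sum_{i=1}^d\nu(D(\y_i))\le\sum_{i=1}^d\nu(Z_0\cap t_iZ_1)\le d\delta^2+\frac{k\delta}{10}.
\]
Hence $\delta=0$ or $\delta\ge1/500$. Since $\widehat A\setminus\{1\}=BZ_0\cup D(\z)$, in either case
\begin{equation}\label{dual}
\nu(\widehat A\setminus\{1\})\le500\,\nu(Z_0\cup Z_1)+\nu(D(\z)).
\end{equation}
By ergodic decomposition, \eqref{dual} holds for all $B$-invariant probability measures.

Consider a unitary representation of $V$ with almost invariant unit vectors $\xi_n$. As $\Gamma\times B$ has property (T), we may assume that they are $(\Gamma\times B)$-invariant. Their spectral measures $\nu_n$ on $\widehat A$ are then $B$-invariant. Property (T) of $\Z^3\rtimes\Gamma$ gives $\nu_n(D(\eta))\to0$ for each $\eta\in M$, so $\nu_n(\{1\})\to1$ by \eqref{dual}. For large $n$, the projection of $\xi_n$ onto the $A$-invariant vectors is therefore nonzero and $V$-invariant. Thus $V$ has property (T).

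For $f\in P$ and $n\in\Z$, the element $f+n\z$ vanishes in $M_v$ if and only if $f$ is an integer combination of relators and $n+\sum n_{b,j}v_j=0$, where $n_{b,j}$ is the coefficient of $br_j$. These coefficients are unique by Lemma \ref{isoperimetric}. So the condition is clopen in $v$, which proves continuity.

The group $\Gamma\times B$ is ICC and torsion-free. Since $M_v$ is torsion-free, so is $\Z^3\otimes M_v$, and all of its nonzero elements have infinite $\Gamma$-orbits. Hence $G(v)$ is ICC and torsion-free. It has an infinite amenable normal subgroup, so its $\ell^2$-Betti numbers vanish by \cite{CG}.
\end{proof}

\section{Construction of orbit equivalences}

The aim of this section is the following result.

\begin{theorem}\label{OE}
If $v,w\in\Z^{\N}$ and $v-w$ is bounded, then $G(v)$ and $G(w)$ are orbit equivalent.
\end{theorem}

For a pmp action $B\curvearrowright Y$, we write $L^{1/2}(Y)$ for the $\Z[B]$-module of real measurable functions $f$ with $\int|f|^{1/2}<\infty$. It is complete for the $B$-invariant metric $\int|f-f'|^{1/2}$.

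\begin{lemma}\label{solve}
For every bounded $u\in\Z^{\N}$ there are a pmp action $B\curvearrowright Y$ and a module homomorphism $\Phi:P\to L^{1/2}(Y)$ which vanishes on the vertex relators and sends each $r_j$ to the constant function $u_j$.
\end{lemma}

\begin{proof}
Taking products of actions, we see that the sequences $u$ for which the conclusion holds form a group. So we may assume that $u\in\{0,1\}^{\N}$.

We start from the example in \cite[\S2]{PRWW}. Let $N$ be a random variable taking the value $2^n$ with probability $2^{-n-1}$, for $n\ge0$. The triple $(N,N,-2N)$ has sum $0$, and the triple $(2N,1,-2N)$ has sum $1$. The law of $N$ is the average of the law of $2N$ and the point mass at $1$. So after permuting each triple by an independent uniformly random permutation, all six coordinates have one and the same law. Let $f_0$ be a function on $[0,1]$ with this law; then $\int|f_0|^{1/2}<\infty$.

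Two integer valued functions on $[0,1]$ with equal laws differ by a measure preserving automorphism. By Lemma \ref{triples}(1), we can therefore define a pmp action on $[0,1]$ of the subgroup generated by the $a_{j,i}$ such that $\sum_ia_{j,i}f_0=u_j$ for all $j$. Let $B\curvearrowright Y$ be the coinduced action. Its restriction to that subgroup factors onto $[0,1]$. Pulling back $f_0$, we get $f\in L^{1/2}(Y)$ with $\sum_ia_{j,i}f=u_j$ for all $j$.

Put $f_d=f$, and $f_i=0$ for $2\ell<i<d$. The homomorphism $\y_i\mapsto f_i$ vanishes on the vertex relators exactly when, for all $1\le n\le\ell$,
\[
f_n=-\frac1{4d^2}\sum_{i\ne n}\lambda_{ni}f_i\qquad\text{and}\qquad f_{\ell+n}=-\frac1{4d^2}\sum_{i\ne\ell+n}\lambda'_{ni}\,t_{\ell+n}t_i^{-1}f_i.
\]
The coefficients in these sums lie in $\{0,1\}$. So the right sides define a self-map of $L^{1/2}(Y)^{2\ell}$ whose Lipschitz constant for the maximum metric is at most $d(4d^2)^{-1/2}=1/2$. Its fixed point provides $f_1,\dots,f_{2\ell}$.
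\end{proof}

\begin{proof}[Proof of Theorem \ref{OE}]
Apply Lemma \ref{solve} to $u=v-w$, and let $\Gamma$ act trivially on $Y$. Let $\widetilde M\supset M_w$ be the quotient of $P\oplus\R\z$ by the relations defining $M_w$, and put $\widetilde G=(\Z^3\otimes\widetilde M)\rtimes(\Gamma\times B)$. This group contains $G(w)$, and it has a normal subgroup $\Z^3\otimes\R\z\cong\R^3$ with quotient $\overline G$. We give each coset of $\R^3$ the Lebesgue measure. Since $\Gamma<\SL_3(\R)$, the resulting measure on $\widetilde G$ is invariant under left and right translations.

For a.e. $\omega\in Y$, the formula
\[
\Psi_\omega(f+n\z)=f+(n+\Phi(f)(\omega))\z,\qquad f\in P,\ n\in\Z,
\]
fixes the vertex relators and sends $br_j-v_j\z$ to $br_j-w_j\z$. It thus defines a homomorphism $\Psi_\omega:M_v\to\widetilde M$, and $\Psi_{b\omega}(b\eta)=b\Psi_\omega(\eta)$ for $b\in B$ and $\eta\in M_v$. Consequently the rules
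\[
a(\omega,g)=(\omega,(1\otimes\Psi_\omega)(a)\,g),\qquad q(\omega,g)=(q\omega,qg),
\]
for $a\in\Z^3\otimes M_v$ and $q\in\Gamma\times B$, define a measure preserving action of $G(v)$ on $Y\times\widetilde G$. It commutes with the action of $G(w)$ by right translations on $\widetilde G$.

Each of $G(v)$ and $G(w)$ permutes the fibers of the map $Y\times\widetilde G\to\overline G$ transitively. In each group, the stabilizer of the fiber $Y\times\R^3$ is $\Z^3\otimes\z$, which acts on it by integer translations. Therefore $Y\times[0,1)^3$ is a fundamental domain for both actions.
\end{proof}

\section{Cocycle rigidity}

We next prove a partial converse to Theorem \ref{OE}. Recall that $I_n=\{j\in\N\mid n!\le j<(n+1)!\}$.

\begin{theorem}\label{rigid}
Let $v,w\in\Z^{\N}$ be constant on each $I_n$. If $G(w)$ measurably embeds into $G(v)$, then $v$ is bounded on $\{j\mid w_j=0\}$.
\end{theorem}

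We begin with some facts about cocycles into $\Gamma$, obtained by standard arguments of Furstenberg and Zimmer (see \cite{Zi}). Let $\mathrm{Gr}$ be the space of all lines and planes through the origin of $\R^3$.

\begin{lemma}\label{parabolic}
Let $L\curvearrowright(X,\mu)$ be a pmp action of a property (T) group and $c:L\times X\to\Gamma$ a cocycle. If the action $g(x,W)=(gx,c(g,x)W)$ on $X\times\mathrm{Gr}$ preserves a probability measure $\widetilde\mu$ that projects to $\mu$, then $c$ is trivial.
\end{lemma}

\begin{proof}
Lift $c$ to an ergodic component of $\widetilde\mu$ and view it as a cocycle into $\SL_3(\R)$. It is cohomologous to a cocycle into the stabilizer of a line or of a plane, a group of the form $\R^2\rtimes\GL_2(\R)$. Both $\GL_2(\R)$ and $\R^2\rtimes\mathrm O(2)$ have the Haagerup property. Applying Proposition \ref{facts}(2) to these two groups in turn, we see that the lift is cohomologous to a cocycle into a compact subgroup. As $\Gamma$ is discrete in $\SL_3(\R)$, the lift is tight as a cocycle into $\Gamma$. By Proposition \ref{facts}(1), it is tight over $\widetilde\mu$. So $c$ is tight, and hence trivial.
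\end{proof}

\begin{corollary}\label{commuting}
Let $\Gamma\times B\curvearrowright(X,\mu)$ be a pmp action and $c$ a cocycle over it with values in $\Gamma$. Assume that $c|\Gamma$ is nowhere trivial.
\begin{enumerate}
\item If $E'$ is a countable $\Q$-vector space, every $(c|\Gamma)$-equivariant map from a $\Gamma$-invariant subset of $X$ to $\Q^3\otimes E'$ vanishes almost everywhere.
\item $c|B$ is trivial.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Otherwise some coordinate of the map gives an equivariant family of lines over a non-null $\Gamma$-invariant set. This contradicts Lemma \ref{parabolic}.

(2) By Proposition \ref{facts}(1), there are $\gamma_n\in\Gamma$ with $c(\gamma_n,\cdot)\to\infty$ in measure. Let $\mathbb P$ be the projective space of real $3\times3$ matrices, and let $\mu_n$ be the image of $\mu$ under the map $x\mapsto(x,\gamma_nx,[c(\gamma_n,x)])$ into $X\times X\times\mathbb P$. As $B$ commutes with $\gamma_n$, this measure is invariant under the action
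\[
b(x,x',[T])=(bx,bx',[c(b,x')\,T\,c(b,x)^{-1}]),\qquad b\in B.
\]
Realize $X$ as a compact metric space, and pass to a weak limit $\mu_\infty$ along a subsequence. The first two marginals are always $\mu$, so we have convergence against all functions $f(x)f'(x')f''([T])$ with $f,f'$ bounded measurable and $f''$ continuous. Since $c(b,\cdot)$ takes countably many values, it follows that $\mu_\infty$ is $B$-invariant. The function $|\det T|/\|T\|^3$ has integral zero against $\mu_\infty$, so $\mu_\infty$ is concentrated on singular matrices. Now apply Lemma \ref{parabolic} to the image of $\mu_\infty$ under $(x,x',[T])\mapsto(x,\ker T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We enlarge $G(v)$ to the torsion-free group
\[
H=(\Q^3\otimes M_v)\rtimes(\Gamma\times B).
\]
It acts transitively on $\Q^3\otimes E$ by affine maps. The stabilizer of $0$ is $\Lambda\times B$, where $\Lambda=(\Q^3\otimes\z)\rtimes\Gamma$. By Lemma \ref{injective}, there are an ergodic pmp action $G(w)\curvearrowright(X,\mu)$ and an injective cocycle $\alpha:G(w)\times X\to H$. Let $\alpha_\Gamma$ and $\alpha_B$ be its projections to $\Gamma$ and $B$. We are free to replace $\alpha$ by a cohomologous cocycle.

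\begin{claim}\label{c1}
The cocycles $\alpha_B|\Gamma$ and $\alpha_\Gamma|B$ are trivial, while $\alpha_\Gamma|\Gamma$ and $\alpha_B|B$ are nowhere trivial.
\end{claim}

Let $L$ be $\Gamma$ or $B$. Suppose that $\alpha_\Gamma|L$ and $\alpha_B|L$ are both trivial on a non-null $L$-invariant set. On this set $\alpha|L$ is cohomologous to a cocycle into the abelian group $\Q^3\otimes M_v$. It is then trivial by Proposition \ref{facts}(2), contrary to Lemma \ref{injective}.

Now $\alpha_B|\Gamma$ is trivial by Proposition \ref{facts}(3), so $\alpha_\Gamma|\Gamma$ is nowhere trivial. Corollary \ref{commuting}(2) shows that $\alpha_\Gamma|B$ is trivial, and therefore $\alpha_B|B$ is nowhere trivial.

\begin{claim}\label{c2}
We may assume that $\alpha(B\times X)\subset B$.
\end{claim}

By Claim \ref{c1}, we may first assume that $\alpha|\Gamma$ takes values in $N=(\Q^3\otimes M_v)\rtimes\Gamma$. A \emph{flat} is a subset of $\Q^3\otimes E$ of the form $\xi+\Q^3\otimes U$, where $U$ is a finite dimensional subspace of $E$, called its \emph{direction}. The countable set $\mathcal A$ of flats is $H$-invariant, and $N$ preserves directions. Let $\mathcal S$ be the set of $(\alpha|\Gamma)$-equivariant maps $X\to\mathcal A$, modulo null sets.

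We check that $\mathcal S\ne\emptyset$. Write $E$ as an increasing union of finite dimensional subspaces $U_n$. Each element of $N$ preserves the flat $\Q^3\otimes U_n$ for all large $n$. So the indicator functions of the sets $X\times\{\Q^3\otimes U_n\}$ are almost $\Gamma$-invariant in $L^2(X\times\mathcal A)$. By property (T), their distances to suitable invariant vectors $\xi_n$ tend to zero. The set of $x$ for which $|\xi_n(x,\cdot)|>1/2$ at exactly one flat is $\Gamma$-invariant, carries an equivariant map to $\mathcal A$, and has measure tending to $1$. Patching these maps gives an element of $\mathcal S$.

Let $f,f'\in\mathcal S$. On the $\Gamma$-invariant set where their directions are given subspaces $U$ and $U'$, the difference $f-f'$ defines an $(\alpha_\Gamma|\Gamma)$-equivariant map to $\Q^3\otimes(E/(U+U'))$. It vanishes by Corollary \ref{commuting}(1). So $f(x)\cap f'(x)$ is nonempty for a.e. $x$, and $f\cap f'\in\mathcal S$. Since decreasing sequences of flats are eventually constant, $\mathcal S$ is closed under countable intersections. It therefore has a least element $f$, namely the one minimizing $\int\arctan(\dim f(x))\,d\mu(x)$.

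For $b\in B$, sending $f'\in\mathcal S$ to the map $x\mapsto\alpha(b,x)^{-1}f'(bx)$ is an order automorphism of $\mathcal S$, because $b$ commutes with $\Gamma$. It must fix $f$. So $f$ is $(\alpha|B)$-equivariant, and its direction is $(\alpha_B|B)$-equivariant. By Corollary \ref{far2}(1), $\alpha_B|B$ is trivial on the set where this direction is nonzero. That set is null by Claim \ref{c1}, so $f(x)$ is a.e. a single point. Translating this point to $0$, we may assume that $\alpha|B$ takes values in $\Lambda\times B$.

Since $\alpha_\Gamma|B$ is trivial, the $\Lambda$-component of $\alpha|B$ is cohomologous to a cocycle into $\Q^3\otimes\z$. It is thus trivial by Proposition \ref{facts}(2), and Claim \ref{c2} follows.

\medskip
From now on we assume that $\alpha(B\times X)\subset B$. Let $u=(1,0,0)\otimes\y\in G(w)$.

\begin{claim}\label{c3}
The number $\delta=\mu\{\alpha(u,\cdot)\notin\Lambda\times B\}$ is positive.
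\end{claim}

Suppose that $\delta=0$. For $b\in B$, the element
\[
\alpha(bub^{-1},bx)=\alpha(b,ux)\alpha(u,x)\alpha(b,x)^{-1}
\]
then lies in $\Lambda\times B$ and has the same $\Lambda$-component as $\alpha(u,x)$. Moreover, $\alpha_B$ is tight on the abelian normal subgroup $\Z^3\otimes M_w$, by Proposition \ref{facts}(4). So there is a finite subset of $H$ which, for every $b\in B$, contains $\alpha(bub^{-1},\cdot)$ with probability at least $1/2$. But the elements $bub^{-1}$ are distinct by Corollary \ref{far2}(1). This contradicts Lemma \ref{injective} and proves Claim \ref{c3}.

\medskip
Put $\varepsilon=\delta/10$ and $s_{j,i}=a_{j,i}^{-1}a_{j,i+1}\in R_j$, where $i$ is read modulo $3$.

\begin{claim}\label{c4}
There is $C$ such that, for all sufficiently large $j$ with $w_j=0$, the element $\alpha(s_{j,1},\cdot)$ belongs with probability at least $3\varepsilon$ to the set
\[
\bigcup\{B_CR_{j'}B_C\mid j'\le j,\ |v_{j'}|\le C\}.
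\]
\end{claim}

Choose a finite set $F\subset H$ with $\mu\{\alpha(u,\cdot)\notin F\}<\varepsilon$. If $w_j=0$, then $r_j=0$ in $M_w$, and so
\[
u\,s_{j,1}\,u\,s_{j,2}\,u\,s_{j,3}=e\quad\text{in }G(w).
\]
Applying $\alpha(\cdot,x)$ and the cocycle identity, we get a relation $f_1h_1f_2h_2f_3h_3=e$ in $H$. Here each $f_i$ has the law of $\alpha(u,\cdot)$, and $h_i\in B$ has the law of $\alpha(s_{j,i},\cdot)$. Write $f_i=\xi_i\gamma_ib_i$ with $\xi_i\in\Q^3\otimes M_v$, $\gamma_i\in\Gamma$ and $b_i\in B$. Put $g_1=e$, $g_2=b_1h_1$ and $g_3=b_1h_1b_2h_2$. The relation gives $g_3=(b_3h_3)^{-1}$ and
\begin{equation}\label{hexagon}
g_1\xi_1+g_2(\gamma_1\xi_2)+g_3(\gamma_1\gamma_2\xi_3)=0.
\end{equation}

Regard $\Q^3\otimes M_v$ as $(\Q\otimes M_v)^3$. When $f_1,f_2,f_3\in F$, the coordinates of $\xi_1$, $\gamma_1\xi_2$ and $\gamma_1\gamma_2\xi_3$ lie in a fixed finite set. Let $C_0$ be the constant that Corollary \ref{far2}(2) gives for this set, enlarged so that $|b_i|\le C_0$ whenever $f_i\in F$, and put $C=2C_0$. By Corollary \ref{tail} applied to $\alpha_B$, there are $p>0$ and $C_1$, independent of $j$, such that $|h_1|\le C_1|s_{j,1}|^{1/p}$ with probability at least $1-\varepsilon$. By Lemma \ref{injective}, for large $j$ each of the events $|h_i|>C$ has probability at least $1-\varepsilon$. So with probability at least $\delta-7\varepsilon=3\varepsilon$, all of the following hold:
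\[
f_1\notin\Lambda\times B,\qquad f_1,f_2,f_3\in F,\qquad|h_1|,|h_2|,|h_3|>C,\qquad|h_1|\le C_1|s_{j,1}|^{1/p}.
\]
In that case some coordinate of $\xi_1$ lies outside $\Q\z$, and the $g_i$ are at mutual distances greater than $C_0$. Applying Corollary \ref{far2}(2) to that coordinate of \eqref{hexagon}, we find $j'$ with $|v_{j'}|\le C$ and $h_1\in B_CR_{j'}B_C$. Some element of $R_{j'}$ then has length at most $C_1|s_{j,1}|^{1/p}+2C$, which for large $j$ is at most $(j|s_{j,1}|)^j$. Lemma \ref{triples}(2) gives $j'\le j$, proving Claim \ref{c4}.

\medskip
Finally, suppose that $v$ is unbounded on $\{j\mid w_j=0\}$. Then there are arbitrarily large $n$ such that $w_j=0$ and $|v_j|>C$ for all $j\in I_n$. For such $n$ and $j\in I_n$, the set in Claim \ref{c4} is contained in $F_n=\bigcup_{j'<n!}B_CR_{j'}B_C$. We have $|F_n|\le6|B_C|^2n!$, while the elements $s_{j,1}$, $j\in I_n$, are distinct and number $n\cdot n!$. By Lemma \ref{injective}, there is $K$ independent of $n$ such that
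\[
3\varepsilon\,n\cdot n!\le\sum_{j\in I_n}\mu\{\alpha(s_{j,1},\cdot)\in F_n\}\le\varepsilon\,n\cdot n!+6K|B_C|^2n!.
\]
This is false for large $n$.
\end{proof}

\section{Proof of Theorem \ref{A}}

We first combine the results of the last three sections.

\begin{theorem}\label{linfty}
There is a continuous map $x\mapsto H_x$ from $\Z^{\N}$ to $\Quot(V)$, whose values are ICC, torsion-free, property (T) groups with vanishing $\ell^2$-Betti numbers, such that the following are equivalent for $x,y\in\Z^{\N}$:
\begin{enumerate}
\item $x-y$ is bounded;
\item $H_x$ and $H_y$ are orbit equivalent;
\item $H_x$ and $H_y$ are measure equivalent;
\item $H_x$ measurably embeds into $H_y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n\mapsto(i_n,l_n)$ be a bijection from $\N$ to $\N\times\Z$. Define $v(x)\in\Z^{\N}$ by $v(x)_j=x_{i_n}-l_n$ for $j\in I_n$, and put $H_x=G(v(x))$. Continuity and the properties of $H_x$ follow from Proposition \ref{groups}.

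If $x-y$ is bounded, then so is $v(x)-v(y)$. Hence (1) implies (2) by Theorem \ref{OE}. Clearly (2) implies (3), and (3) implies (4). Assume (4). For $i\in\N$, choose $n$ with $(i_n,l_n)=(i,x_i)$. On $I_n$ we have $v(x)=0$ and $v(y)=y_i-x_i$. So Theorem \ref{rigid} gives (1).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
It suffices to find a continuous map $F:\{0,1\}^{\N}\to\Z^{\N}$ such that $F(x)-F(y)$ is bounded exactly when $(x,y)\in\mathcal R$, since we can then put $G_x=H_{F(x)}$. We use a variant of Rosendal's argument \cite{Ro}.

Write $\mathcal R=\bigcup_{n\in\N}\mathcal R_n$ with each $\mathcal R_n$ compact and symmetric. For $l\in\N$, form a graph on $\{0,1\}^l$ by joining the restrictions $x|l$ and $y|l$ by an edge of length $n$ whenever $(x,y)\in\mathcal R_n$. Let $d_l$ be the minimum of $l$ and the path metric. Let $F(x)$ list, in a fixed order, the integers $d_l(x|l,s)$ for $l\in\N$ and $s\in\{0,1\}^l$. Then $F$ is continuous, and
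\[
\|F(x)-F(y)\|_\infty=\sup_ld_l(x|l,y|l).
\]
If $(x,y)\in\mathcal R_n$, this supremum is at most $n$. Conversely, suppose it is at most $n$. For each $l>n$ there is a path from $x|l$ to $y|l$ with at most $n$ edges, each coming from a pair in $\mathcal R_1\cup\dots\cup\mathcal R_n$. By compactness, these pairs converge along a subsequence to a finite chain of $\mathcal R$-related points from $x$ to $y$. So $(x,y)\in\mathcal R$.
\end{proof}

\section{Measure equivalence on the space of marked property (T) groups}\label{sec:Borel}

\subsection{Borel reducibility}
Given equivalence relations $\mathcal R$ and $\mathcal S$ on Polish spaces, one says that $\mathcal R$ is \emph{Borel reducible} to $\mathcal S$ if $\mathcal R=(f\times f)^{-1}(\mathcal S)$ for some Borel map $f$. A $K_\sigma$ equivalence relation is \emph{complete} if all $K_\sigma$ equivalence relations are Borel reducible to it. Rosendal \cite{Ro} proved that every $K_\sigma$ equivalence relation is Borel reducible to the relation $x-y\in\ell^\infty$ on $\R^{\N}$. By taking integer parts, $\R^{\N}$ can be replaced by $\Z^{\N}$.

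\subsection{The space of marked property (T) groups}
The space of marked finitely generated groups is the increasing union of the compact open sets $\Quot(\mathbb F_n)$; see \cite[\S7.2]{IT}. We let $\GT$ be the subspace of groups with property (T). By a theorem of Shalom \cite{Sh} (see also \cite{Oz}), each marked property (T) group is a quotient of a finitely presented one. So $\GT$ is the union of countably many compact open sets $\Quot(L)$, with $L$ a property (T) group.

\subsection{Limits of couplings}

\begin{theorem}\label{upper}
Let $L$ and $L'$ be property (T) groups. Measurable embeddability, measure equivalence and orbit equivalence each define a $K_\sigma$ subset of $\Quot(L)\times\Quot(L')$.
\end{theorem}

The proof encodes a coupling as a measure on partial bijections, in the spirit of Monod's randomorphisms \cite{Mo}.

\begin{proof}
Fix word lengths on $L$ and $L'$, and give their quotients the induced word lengths. Fix $p\in(0,1)$ for which Theorem \ref{integrable} holds for both $L$ and $L'$. We regard a coupling of $G\in\Quot(L)$ and $H\in\Quot(L')$ as an $(L\times L')$-space. For $C\in\N$, let $\mathcal E_C$ be the set of pairs $(G,H)$ that have an ergodic coupling such that, in the notation of \S\ref{sec:ME},
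\[
m(X\cap Y)=1,\qquad m(X)\le C,\qquad\int_X|\alpha(g,x)|^p\,dm(x)\le C|g|\quad(g\in L).
\]
Define $\mathcal M_C$ by requiring in addition the same two inequalities for $Y$ and $\beta$. Define $\mathcal O_C$ by requiring furthermore that $m(X)=m(Y)$.

By Theorem \ref{integrable}, the fundamental domains of finite measure in an ergodic coupling can be chosen to have $L^p$-integrable cocycles. This does not change their measures. After translating $Y$ by an element of $G$ and rescaling $m$, we also have $m(X\cap Y)=1$. So our three relations are contained in $\bigcup_C\mathcal E_C$, $\bigcup_C\mathcal M_C$ and $\bigcup_C\mathcal O_C$, respectively. It remains to show that they contain the closures of $\mathcal E_C$, $\mathcal M_C$ and $\mathcal O_C$, respectively.

Let $(G_n,H_n)\in\mathcal E_C$ converge to $(G,H)$. Choose couplings $(\Omega_n,m_n)$ as above, with fundamental domains $X_n,Y_n$ and cocycles $\alpha_n$, and put $Z_n=X_n\cap Y_n$. Let $\Omega$ be the locally compact space of nonempty subsets of $L\times L'$, on which $L\times L'$ acts by right translations. It is covered by the compact open sets $[g,h]=\{\Theta\mid(g,h)\in\Theta\}$. By ergodicity, the formula
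\[
\Theta_n(\omega)=\{(g,h)\in L\times L'\mid gh\omega\in Z_n\}
\]
defines a.e. an equivariant map $\Omega_n\to\Omega$. The image $\nu_n$ of $m_n$ is an invariant measure giving mass $1$ to every $[g,h]$. Along a subsequence, the measures $\nu_n$ converge on all compact open sets to an invariant Radon measure $\nu$ with the same property.

Since $Z_n$ lies in both fundamental domains, $\nu_n$-a.e. $\Theta$ is the full preimage of the graph of a bijection between subsets of $G_n$ and $H_n$. The corresponding statement for $G$ and $H$ asserts that countably many compact open sets are null, and each of these sets is $\nu_n$-null for large $n$. So $\nu$-a.e. $\Theta$ is the preimage of the graph of a bijection between nonempty subsets of $G$ and $H$. In particular, the action on $(\Omega,\nu)$ factors through $G\times H$.

Write $\dom\Theta$ for the projection of $\Theta$ to $L$. Enumerate $L=\{g_1,g_2,\dots\}$ with $g_1=e$, and put
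\[
X^i=\{\Theta\in[g_i,e]\mid g_l\notin\dom\Theta\text{ for all }l<i\},\qquad X=\bigsqcup_iX^i.
\]
Then $X$ is a fundamental domain for $H$ on $(\Omega,\nu)$. Likewise $\Theta_n^{-1}(X)$ is a fundamental domain for $H_n$ on $\Omega_n$, so $\nu_n(X)=m_n(X_n)\le C$. Exchanging the two coordinates gives a fundamental domain $Y$ for $G$.

We claim that for every $g\in L$,
\begin{equation}\label{laws}
\text{the law of $\dom\Theta$ under $\nu_n|_{[g,e]}$ converges weakly to its law under $\nu|_{[g,e]}$.}
\end{equation}
Let $\dom_t\Theta$ be the set of $g'\in L$ such that $(g',h)\in\Theta$ for some $h$ with $|h|\le t$. The map $\dom_t$ is continuous and increases to $\dom$ as $t\to\infty$. If $(g,e)$ and $(g',h)$ belong to $\Theta_n(\omega)$, then $h$ maps to $\alpha_n(g'g^{-1},g\omega)$ in $H_n$. Markov's inequality thus gives
\[
\nu_n\{\Theta\in[g,e]\mid g'\in\dom\Theta\setminus\dom_t\Theta\}\le C|g'g^{-1}|\,t^{-p}
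\]
for all $n$, and \eqref{laws} follows. In particular $\nu_n(X^i)\to\nu(X^i)$, so $\nu(X)\le C$ by Fatou's lemma. Thus $G$ measurably embeds into $H$. If the couplings witness that $(G_n,H_n)\in\mathcal M_C$, then symmetrically $\nu(Y)\le C$, and $G$ and $H$ are measure equivalent.

Suppose finally that they witness $(G_n,H_n)\in\mathcal O_C$. We may assume that $\rho_n=1/m_n(X_n)=1/m_n(Y_n)$ converges to some $\rho\ge1/C$. Let $\theta$ and $\kappa$ be the probability measure and the spectral gap associated with $L$ in \S3, and put $Z=[e,e]\subset X\cap Y$. For $x\in X_n$ we have $\dom\Theta_n(x)=\{g\mid g\cdot x\in Z_n\}$. Since $L\curvearrowright X_n$ is ergodic, the spectral gap gives
\[
\int_Z|\theta^l(\dom\Theta)-\rho_n|^2\,d\nu_n(\Theta)\le(1-\kappa/2)^{2l}\quad\text{for all }l\in\N.
\]
By \eqref{laws}, the same inequality holds for $\nu$ and $\rho$. On the other hand, by the mean ergodic theorem for $L\curvearrowright(X,\nu)$, the functions $\theta^l(\dom\Theta)$ converge in $L^2(X,\nu)$ to the conditional expectation of $1_Z$ onto the invariant sets. This expectation therefore equals $\rho$ on $Z$, and hence on $X$, because $Z$ meets every orbit. So every $(G\times H)$-invariant measurable set $\Omega'\subset\Omega$ satisfies $\nu(Z\cap\Omega')=\rho\,\nu(X\cap\Omega')$. The same is true with $Y$ in place of $X$, and thus $\nu(X\cap\Omega')=\nu(Y\cap\Omega')$.

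By the usual exhaustion argument, there are then a countable partition $X=\bigsqcup_iD_i$ and elements $(g'_i,h'_i)\in G\times H$ such that $Y=\bigsqcup_ig'_ih'_iD_i$, up to null sets. The set $\bigsqcup_ih'_iD_i$ is a fundamental domain for both $G$ and $H$, so these groups are orbit equivalent.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}[Proof of Theorem \ref{B}]
The space $\GT\times\GT$ is a countable union of sets $\Quot(L)\times\Quot(L')$ as in Theorem \ref{upper}, and the intersection of two $K_\sigma$ sets is $K_\sigma$. This proves (1). A choice of generators of $V$ embeds $\Quot(V)$ continuously into $\GT$, so (2) follows from Theorem \ref{linfty} and Rosendal's theorem.
\end{proof}

\begin{thebibliography}{DKLMT22}

\bibitem[Ad96]{Ad} S. Adams, \emph{Reduction of cocycles with hyperbolic targets}, Ergodic Theory Dynam. Systems \textbf{16} (1996).

\bibitem[BFS13]{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013).

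\bibitem[BHV08]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[CG86]{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology \textbf{25} (1986).

\bibitem[CS83]{CS} R. Chen and L. A. Shepp, \emph{On the sum of symmetric random variables}, Amer. Statist. \textbf{37} (1983).

\bibitem[CT11]{CT} Y. Cornulier and R. Tessera, \emph{A characterization of relative Kazhdan property T for semidirect products with abelian groups}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

\bibitem[DKLMT22]{DKLMT} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, \emph{Quantitative measure equivalence between amenable groups}, Ann. H. Lebesgue \textbf{5} (2022).

\bibitem[FSa26]{FSa} F. Fournier-Facio and R. Sauer, \emph{Kazhdan groups of dimension $16$ with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074.

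\bibitem[FSu25]{FSu} F. Fournier-Facio and B. Sun, \emph{Dimensions of finitely generated simple groups and their subgroups}, preprint, 2025.

\bibitem[Fu11]{Fu} A. Furman, \emph{A survey of measured group theory}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011; arXiv:0901.0678.

\bibitem[Ga02]{Ga} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).

\bibitem[Gr93]{Gr} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol. 2, Cambridge University Press, 1993.

\bibitem[IT25]{IT} A. Ioana and R. Tucker-Drob, \emph{A continuum of non-measure equivalent groups}, arXiv:2512.04531.

\bibitem[Jo00]{Jo} P. Jolissaint, \emph{Borel cocycles, approximation properties and relative property T}, Ergodic Theory Dynam. Systems \textbf{20} (2000).

\bibitem[KL97]{KL} A. S. Kechris and A. Louveau, \emph{The classification of hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. \textbf{10} (1997).

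\bibitem[LN23]{LN} A. L\'opez Neumann, \emph{Finitely presented simple groups and measure equivalence}, Colloq. Math. \textbf{172} (2023).

\bibitem[Mo06]{Mo} N. Monod, \emph{An invitation to bounded cohomology}, Proceedings of the International Congress of Mathematicians, Vol. II, 2006.

\bibitem[MS04]{MS} N. Monod and Y. Shalom, \emph{Cocycle superrigidity and bounded cohomology for negatively curved spaces}, J. Differential Geom. \textbf{67} (2004).

\bibitem[OW80]{OW} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. \textbf{2} (1980).

\bibitem[Oz16]{Oz} N. Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu \textbf{15} (2016); arXiv:1312.5431.

\bibitem[PRWW19]{PRWW} G. Puccetti, P. Rigo, B. Wang and R. Wang, \emph{Centers of probability measures without the mean}, J. Theoret. Probab. \textbf{32} (2019); arXiv:1704.02660.

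\bibitem[Ro05]{Ro} C. Rosendal, \emph{Cofinal families of Borel equivalence relations and quasiorders}, J. Symbolic Logic \textbf{70} (2005).

\bibitem[Sh00]{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem[SS96]{SS} M. Sipser and D. A. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory \textbf{42} (1996).

\bibitem[Ta81]{Ta} R. M. Tanner, \emph{A recursive approach to low complexity codes}, IEEE Trans. Inform. Theory \textbf{27} (1981).

\bibitem[Zi84]{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
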